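\documentclass[12pt]{amsbook}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qab}{\mathbb{Q}^{\mathrm{ab}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\mr}{\mathrm}
\newcommand{\Ree}{{}^2F_4}
\newcommand{\gal}[1]{\Gamma_{#1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\frontmatter
\title{Regular realizations of the large Ree groups}
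\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q=2^{2m+1}$, with $m\geq 1$. We prove that the Ree group ${}^2F_4(q)$ is the Galois group of a regular extension of $K(w)$, where $K$ is the maximal real subfield of $\mathbb{Q}(\mu_{q-1})$. This solves the regular inverse Galois problem over $\mathbb{Q}^{\mathrm{ab}}$ for this family of simple groups. The extension comes from a one-parameter family of $F_4(q)$-torsors on the four-punctured line, restricted to a fixed point of an involution. We also find that the automorphism group of ${}^2F_4(8)$ is a Galois group over $\mathbb{Q}$.
\end{abstract}

\maketitle
\tableofcontents
\mainmatter

\chapter{Introduction}

\section{Introduction}
Let $K$ be a field of characteristic zero. A finite group is \emph{regular over} $K$ if it is the Galois group of an extension of the rational function field $K(w)$ in which $K$ is algebraically closed. By Riemann's existence theorem every finite group is regular over $\Qb$, and the regular inverse Galois problem asks how far the field of constants can be lowered. The maximal abelian extension $\Qab$ is the natural first goal, since it is the field that the rigidity method reaches without any rationality condition on conjugacy classes.

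For simple groups a great deal is known. Belyi (\cite{belyi}) treated the classical groups, and Malle (\cite{malle:exceptional}) most of the exceptional groups of Lie type; these results, and those for the sporadic groups, are collected in \cite[Chapter II]{malle-matzat}. The cases left open there are exceptional groups in small characteristic, among them the large Ree groups $\Ree(q)$ with $q\geq 8$. Later work on exceptional groups, by Yun (\cite{yun}), Guralnick--Malle (\cite{gm}) and Guralnick--L\"ubeck--Yu (\cite{gly}), realizes $E_8(p)$ and $F_4(p)$ over $\Q$ in good characteristic, and Huang--Jackson--Lee--Poonen--Pries--Zhang (\cite{m23}) have recently realized the last sporadic group over $\Q$. We know of no earlier regular realization, over any abelian number field, of any of the groups $\Ree(q)$ with $q\geq 8$. We give one for all of them (see \S\ref{descent}):

\begin{thm}\label{main}
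Let $q=2^{2m+1}$ with $m\geq 1$, and let $K$ be the maximal real subfield of $\Q(\mu_{q-1})$. Then $\Ree(q)$ is regular over $K$, and in particular over $\Qab$.
\end{thm}

It follows that $\Ree(q)$ is a Galois group over every Hilbertian field containing $K$, for instance over every number field containing $K$. Keeping track of field automorphisms gives a little more (see \S\ref{fieldaut}):

\begin{cor}\label{autcor}
Let $K_0\subset K$ be the fixed field of the automorphism induced by $\zeta\mapsto\zeta^2$ on $\mu_{q-1}$. Then $\Aut(\Ree(q))$ is a Galois group over $K_0$. In particular, $\Aut(\Ree(8))$ is a Galois group over $\Q$.
\end{cor}

We do not look for a rigid tuple in the Ree group. Instead we regard $R=\Ree(q)$ as the fixed subgroup of the graph involution $\iota$ of $H=F_4(q)$, and consider $H$-torsors on $\PP^1-\{\pm1,\pm t\}$ on which the symmetry $y\mapsto -y$ acts through $\iota$. Their monodromy has the form
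\begin{equation}\label{tuple}
(a,\;x,\;\iota a,\;\iota x),\qquad a\cdot x\cdot\iota a\cdot\iota x=1 .
\end{equation}
The fiber over the fixed point $y=0$ has a reduction of structure group to $R$. Letting $t$ vary, we obtain an $R$-torsor over the Hurwitz curve that parametrizes these objects. It is this torsor that proves the theorem.

We take $a$ and $x$ in conjugacy classes of the algebraic group $F_4$ of dimensions $16$ and $36$. Since $16+36=\dim F_4$, the tuples (\ref{tuple}) that generate a large subgroup have no deformations. We never count them. The lack of deformations already forces the Hurwitz curve to be unramified over $t=1$, and then all of its components have genus zero (Proposition \ref{genus}). We single out one component by writing down one tuple, glued from a hypergeometric triple in a long root $A_2$ and its image under $\iota$ in a short root $A_2$. The gluing is unique, which makes the corresponding cusp rational (Proposition \ref{cusp}). Finally, two elements of the monodromy group along this component can be computed by hand, and they generate $R$ (Proposition \ref{generation}).

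Several of the ingredients have a long history. Hurwitz spaces and genus zero braid orbits were brought into inverse Galois theory by Fried and Matzat; see \cite{fried-voelklein} and \cite[Chapter III]{malle-matzat}, and see the latter book also for the use of symmetric configurations of branch points. V\"olklein (\cite{voelklein}) realized linear groups through the braid action itself, and rational boundary points of Hurwitz spaces are used, for example, in \cite{debes-emsalem}. The proof of Lemma \ref{twist} combines Weil's infinitesimal criterion (\cite{weil}) with an algebraic version of Goldman's twist flow (\cite{goldman}).

\section{Background: what we take from the literature}\label{background}

\subsection{Algebraic and finite groups}
We use freely the structure theory of Chevalley groups and of their Steinberg endomorphisms, as in \cite{carter} and \cite{malle-testerman}. Beyond that we quote two results. In both, $G$ is the algebraic group of type $F_4$ in characteristic $2$, and $\iota$ is a Steinberg endomorphism with $G^\iota\cong\Ree(q)$.

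\begin{thm}[Malle \cite{malle:maximal}, with the correction of Craven \cite{craven}]\label{maximal}
For $q\geq 8$, every maximal subgroup of $G^\iota$ is of one of the following kinds:\footnote{For the description of the subgroups in (2) inside $G$, see also \cite{lss}. Case (5) is Craven's addition.}
\begin{enumerate}
\item $Q^\iota$, for a proper $\iota$-stable parabolic subgroup $Q$;
\item $N_G(D)^\iota$, for an $\iota$-stable semisimple subgroup $D$ of maximal rank and of type $A_2\tilde A_2$ or $B_2B_2$; here $[N_G(D):D]=2$;
\item an extension of a $\{2,3\}$-group by a torus whose order divides $(q+1)^2$, $(q^2+1)^2$ or $q^4-q^2+1$;
\item $\Ree(q_0)$, where $q=q_0^r$ for an odd prime $r$;
\item $\mr{PGL}_2(13)$, when $q=8$.
\end{enumerate}
\end{thm}

\begin{prop}\label{unipotent}
For a unipotent element $u$ of an algebraic group in characteristic $2$, let $A(u)$ denote the component group of its centralizer.
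\begin{enumerate}
\item (\cite{liebeck-seitz}) In an adjoint group of type $A$, $B$ or $C$, the group $A(u)$ is killed by $2$.
\item (\cite{shinoda}; see also \cite[Chapter 22]{liebeck-seitz}) If $u\in G$ is not regular, then the center of $A(u)$ is killed by $2$.
\item (\cite{lawther}) A regular unipotent element of $G$ has two Jordan blocks on the $26$-dimensional module whose highest weight is the highest short root.
\end{enumerate}
\end{prop}

\subsection{Covers}
From \cite{sga1} we use Abhyankar's lemma, purity of the branch locus, and the split exact sequence of fundamental groups for a family of punctured curves with a section, in characteristic zero. We also use the branch cycle argument (\cite[Chapter I]{malle-matzat}): the Galois action on a geometric fundamental group sends a generator of inertia at a rational puncture to a conjugate of its $n^{th}$ power, where $n$ is given by the cyclotomic character.

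\section{Notation}\label{notation}
Throughout, $q=2^{2m+1}\geq 8$, the field $K$ is as in Theorem \ref{main}, and $\gal{K}=\mr{Gal}(\Qb/K)$, with $\Qb\subset\mathbb{C}$. We fix a generator $s$ of $\F_q^\times$ and put $\theta=2^{m+1}$. Since $\theta^2=2q$, for integers $A$ and $B$ we have
\begin{equation}\label{norm}
s^{A+B\theta}=1\quad\Longrightarrow\quad (q-1)\mid A^2-2B^2 .
\end{equation}

Let $k=\overline{\F}_2$, and let $G$ be the Chevalley group of type $F_4$ over $k$, with its split maximal torus $T$. The long roots are the $\pm e_i\pm e_j$, and the short roots are the $\pm e_i$ and $\frac12(\pm1,\pm1,\pm1,\pm1)$. The cocharacters of $T$ are the vectors in $\Z^4$ with even sum. We write $u_\alpha(c)$ for the root elements, $U_\alpha$ for the root subgroups, and $X_\alpha$ for the root vectors in $\mf{g}=\Lie(G)$. For a set $\Psi$ of roots, $G_\Psi$ is the subgroup generated by the $U_\alpha$ with $\alpha\in\Psi$.

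\chapter{Foundations \& the basic example}
This chapter contains all of the group theory. In \S\ref{review} we fix a model of the Ree group and recall how $G$ acts on its Lie algebra. In \S\ref{pair} we choose two conjugacy classes and construct one solution of (\ref{tuple}). In \S\ref{generating} we attach two elements of the Ree group to this solution and prove that they generate it.

\section{Review of $F_4$ in characteristic $2$}\label{review}
Consider the symmetric linear map
\[
\tau\colon\quad e_1\mapsto e_3+e_4,\quad e_2\mapsto e_3-e_4,\quad e_3\mapsto e_1+e_2,\quad e_4\mapsto e_1-e_2 .
\]
It has square $2$, and it sends short roots to long roots and long roots to twice short roots. It therefore differs from the usual such map by an element of the Weyl group. So there is a bijective isogeny $\tau\colon G\to G$ with
\[
\tau(u_\alpha(c))=u_{\tau\alpha/2}(c)\quad(\alpha\text{ long}),\qquad \tau(u_\beta(c))=u_{\tau\beta}(c^2)\quad(\beta\text{ short}),
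\]
acting on cocharacters by the map above. Its square is the Frobenius over $\F_2$. We put
\[
\iota=\tau^{2m+1},\qquad H=G^{\iota^2}=F_4(q),\qquad R=G^\iota .
\]
By the Lang--Steinberg theorem $R\cong\Ree(q)$, which is a simple group. On cocharacters $\iota$ acts as $\frac{\theta}{2}\tau$.

The short root vectors generate an ideal $\mf{s}$ of $\mf{g}$. Both $\mf{s}$ and $\mf{l}=\mf{g}/\mf{s}$ are irreducible $G$-modules of dimension $26$. The Lie algebra $\mf{l}$ is the sum of the lines $kX_\gamma$, for $\gamma$ long, and a two-dimensional zero weight space $\mf{h}$. A short root element $u_\beta(c)$ acts trivially on $\mf{h}$, and in $\mf{l}$
\begin{equation}\label{shortaction}
u_\beta(c)X_\gamma=X_\gamma+c^2X_{\gamma+2\beta},
\end{equation}
the last term being omitted if $\gamma+2\beta$ is not a root.

\begin{lemma}\label{irreducible}
The centralizer of $R$ in $G$ is trivial, and there is no non-zero $R$-invariant linear form on $\mf{g}$.
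\end{lemma}
\begin{proof}
By Steinberg's restriction theorem (\cite[\S 12]{steinberg}), $\mf{s}$ is an irreducible $kR$-module. So is $\mf{l}$, because it is the pullback of $\mf{s}$ by $\tau$, and $\tau$ restricts to an automorphism of $R$. This gives the second claim. The first follows from Schur's lemma, since $G(k)$ is simple.
\end{proof}

\begin{lemma}\label{longshort}
Let $a\neq1$ belong to a long root subgroup $A$ of $G$, let $b$ be a short root element, and put $z=(ab)^2$.
\begin{enumerate}
\item We have $z^2=1$ and $z=(ba)^2$, and $z$ commutes with $a$ and $b$.
\item Let $X_A$ span the image of $\Lie(A)$ in $\mf{l}$, and suppose that $X=(b-1)X_A$ is non-zero. Then $z\neq1$, and $z-1$ has rank at most $10$ on $\mf{l}$. Moreover, for every parabolic subgroup $Q$ containing $z$, the image of $\Lie(Q)$ in $\mf{l}$ contains $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
In characteristic $2$, the root subgroups of the highest root $e_1+e_2$ and of the highest short root $e_1$ are both central in the unipotent radical of the standard Borel subgroup $B_G$. Every root subgroup is thus normalized by a Borel subgroup. Two Borel subgroups share a maximal torus, so we may assume that $A=U_\alpha$, $a=u_\alpha(c)$ and $b=u_\beta(d)$.

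If $(\alpha,\beta)\geq0$, then $a$ and $b$ commute and $X=0$. Otherwise we may take $\alpha=e_1-e_2$ and $\beta=e_2$. The commutator formula then gives
\[
z=u_{e_1}(cd)\,u_{e_1+e_2}(cd^2),
\]
which implies (1), and $X$ is a non-zero multiple of $X_{e_1+e_2}$. The map $z-1$ sends $\mf{h}$, and the fifteen $X_\gamma$ with $\gamma$ long and $(\gamma,e_1+e_2)\geq0$, into the line $kX$. Its kernel on $\mf{l}$ therefore has dimension at least $16$.

Finally, $Q$ contains a maximal torus $T'$ of $B_G$, and $Q$ is the set of $h$ such that $\nu(c)h\nu(c)^{-1}$ has a limit as $c\to0$, for some cocharacter $\nu$ of $T'$. Both $U_{e_1}$ and $U_{e_1+e_2}$ are root subgroups for $T'$, so the limit exists for $z$ only if it exists for both factors. Hence $U_{e_1+e_2}\subset Q$.
\end{proof}

\section{A hypergeometric pair}\label{pair}
Let $\mc{A}$ be the conjugacy class of long root elements of $G$. Let $\mc{X}$ be the class of $\alpha^\vee(s)u_{\alpha'}(1)$, where $\alpha$ and $\alpha'$ are orthogonal long roots. The centralizer of $\alpha^\vee(s)$ is a Levi subgroup of type $C_3$ and dimension $22$, in which the class of $u_{\alpha'}(1)$ has dimension $6$. Thus
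\begin{equation}\label{dimensions}
\dim\mc{A}=16,\qquad\dim\mc{X}=36 .
\end{equation}
Both classes are stable under $h\mapsto h^n$ when $n$ is odd and $n\equiv\pm1\pmod{q-1}$.

The long roots orthogonal to $e_1$ generate a subgroup $\mr{SL}_4$ of $G$. We order the weights of its natural module $V$, in the coordinates $(e_2,e_3,e_4)$, as
\[
\tfrac12(1,1,1),\quad\tfrac12(1,-1,-1),\quad\tfrac12(-1,1,-1),\quad\tfrac12(-1,-1,1).
\]
Let $L\subset\mr{SL}_4$ be the block diagonal subgroup with blocks of sizes $1$ and $3$, identified with $\mr{GL}_3$ by the second block. Its roots are
\[
\Phi_1=\{\pm(e_2-e_3),\ \pm(e_2-e_4),\ \pm(e_3-e_4)\}.
\]
We have $\iota(G_{\Phi_1})=G_{\Phi_2}$, where
\[
\Phi_2=\{\pm e_2,\ \pm\tfrac12(1,1,-1,1),\ \pm\tfrac12(1,-1,-1,1)\}.
\]
The planes spanned by $\Phi_1$ and $\Phi_2$ are complementary, but not orthogonal.

Put $\lambda=(0,2,-\theta,\theta)$ and $P=\lambda(s)$. Since $\frac\theta2\tau\lambda+\lambda=(q-1)(0,-2,0,0)$, we have
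\begin{equation}\label{antifixed}
\iota(P)=P^{-1}.
\end{equation}
The element $P$ lies in $L$, where it is the diagonal matrix with entries
\[
(p_1,p_2,p_3)=(s,\ s^{-1-\theta},\ s^{-1+\theta}).
\]
By (\ref{norm}) the $p_j$ are distinct, and different from $1$ and $s^{-1}$. We can therefore define $w_1,w_2,w_3\in\F_q^\times$ by the partial fraction expansion
\begin{equation}\label{partial}
\frac{(\xi-1)^2(\xi-s^{-1})}{(\xi-p_1)(\xi-p_2)(\xi-p_3)}=1+\sum_{j=1}^3\frac{w_jp_j}{\xi-p_j}.
\end{equation}
Setting $\xi=0$ shows that $w_1+w_2+w_3=0$. Let $N$ be the $3\times3$ matrix all of whose rows equal $(w_1,w_2,w_3)$. It has rank one and square zero, and \emph{all of its entries are non-zero}. Our basic example is the pair of elements of $L\cap H$
\[
a_0=1+N,\qquad x_0=a_0P .
\]
As $a_0x_0=P$, it satisfies (\ref{tuple}) by (\ref{antifixed}). Part (2) of the next lemma is Levelt's rigidity theorem in rank three (compare \cite[\S3]{beukers-heckman}).

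\begin{lemma}\label{basic}
\begin{enumerate}
\item We have $a_0\in\mc{A}$ and $x_0\in\mc{X}$.
\item Let $n$ be odd, with $n\equiv\pm1\pmod{q-1}$. Suppose that $a,x\in L$, and that $a$, $x$, $ax$ are conjugate in $L$ to $a_0^n$, $x_0^n$, $P^n$, respectively. Then the pair $(a,x)$ is $G$-conjugate to $(a_0,x_0)$.
\item Let $C_1$ be the centralizer of $(a_0,x_0)$ in $G$. Then $C_G(P)=C_1\cdot\iota(C_1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For any matrix $N'$ of rank one,
\begin{equation}\label{charpoly}
\frac{\det(\xi-(1+N')P)}{\det(\xi-P)}=1+\sum_j\frac{N'_{jj}\,p_j}{\xi-p_j}.
\end{equation}
So $x_0\in\mr{GL}_3$ has eigenvalues $1,1,s^{-1}$. It agrees with $P$ on a plane, and $P$ fixes no non-zero vector, so $x_0$ does not fix a plane pointwise. Hence $x_0$ is conjugate in $\mr{SL}_4$ to the direct sum of $\mr{diag}(s,s^{-1})$ and a unipotent Jordan block of size $2$. As $a_0$ is a transvection, this proves (1).

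For (2), a representative of the element $-1$ of the Weyl group normalizes $L$, preserving transvections and inverting eigenvalues. So we may assume that $n\equiv1\pmod{q-1}$, and then that $ax=P$. Now $a=1+N'$ with $N'$ of rank one, and $x=aP$. Comparing (\ref{partial}) and (\ref{charpoly}) gives $N'_{jj}=w_j\neq0$, and so $N'$ is conjugate to $N$ by a diagonal matrix.

For (3), the values of the roots on $\lambda$ are, up to sign, $0$, $1$, $2$, $\theta$, $2\theta$, $1\pm\theta$ and $2\pm\theta$. The value $0$ is taken only by $\pm e_1$ and $\pm(e_3+e_4)$. By (\ref{norm}), $C_G(P)$ is generated by $T$ and the commuting subgroups $S=G_{\{\pm e_1\}}$ and $\iota(S)=G_{\{\pm(e_3+e_4)\}}$. Let $T_1\subset T$ be the two-dimensional subtorus killed by $\Phi_1$. Then $\iota(T_1)$ is the subtorus killed by $\Phi_2$, so $T=T_1\cdot\iota(T_1)$ and $C_G(P)=ST_1\cdot\iota(T_1S)$. Both $S$ and $T_1$ centralize $L$, and so lie in $C_1$.
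\end{proof}

The next lemma concerns arbitrary pairs. It is what allows us to avoid classifying the solutions of (\ref{tuple}).

\begin{lemma}\label{component}
For all $a\in\mc{A}$ and $x\in\mc{X}$, the element $h=ax$ satisfies $h^2\in C_G(h)^\circ$.
\end{lemma}
\begin{proof}
Sorting the short roots into orbits, we find that as an $\mr{SL}_4$-module
\[
\mf{s}\cong k^{\oplus4}\oplus\wedge^2V\oplus V^{\oplus2}\oplus(V^*)^{\oplus2}.
\]
The fixed spaces of $a$ and $x$ on $\mf{s}$ therefore have dimensions $4+4+12=20$ and $4+2+4=10$. Consequently
\begin{equation}\label{four}
\dim\mf{s}^h\geq 20+10-26=4.
\end{equation}
Let $h=h_sh_u$ be the Jordan decomposition and $D=C_G(h_s)$, so that $C_G(h)=C_D(h_u)$. The affine Dynkin diagram has labels $1,2,3,4,2$, so in characteristic $2$ the group $D$ is $G$, or a proper Levi subgroup, or of type $A_2\tilde A_2$.

If $D=G$, then $h$ is unipotent, and it is not regular, by (\ref{four}) and Proposition \ref{unipotent}(3). Its image in $A(h)$ is central, so Proposition \ref{unipotent}(2) applies.

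If $D$ is a proper Levi subgroup, then its center, which contains $h_s$, is connected because $G$ is adjoint. Its simple factors have type $A$, $B$ or $C$, and we apply Proposition \ref{unipotent}(1).

In the last case $D$ is a product of two copies of $\mr{SL}_3$ with common center $\langle h_s\rangle$. The space $\mf{s}^{h_s}$ is the Lie algebra $\mf{sl}_3$ of the short root factor, on which a regular unipotent element of $\mr{SL}_3$ has a two-dimensional fixed space. By (\ref{four}), the component of $h_u$ in this factor is not regular. Its centralizer in $\mr{SL}_3$ is then connected, so $h_s\in C_G(h)^\circ$. Every unipotent element of $\mr{SL}_3$ lies in the identity component of its centralizer, so $h_u\in C_G(h)^\circ$ as well.
\end{proof}

\section{Generating the Ree group}\label{generating}
Put $b_0=\iota(a_0)$ and $\mu=(-4\theta,\,-2,\,-4-\theta,\,-4+\theta)$, and define
\[
g=\mu(s),\qquad z=(a_0b_0)^2 .
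\]
We have $\frac\theta2\tau\mu-\mu=-(q-1)(0,2,4,4)$, so $g\in R$. By Lemma \ref{longshort}(1), also $z\in R$. The roots in $\Phi_1$ take the same values on $\mu$ as on $\lambda$, so $g^{-1}P$ centralizes $L$, and
\begin{equation}\label{gP}
ga_0g^{-1}=Pa_0P^{-1},\qquad gx_0g^{-1}=Px_0P^{-1}.
\end{equation}

\begin{lemma}\label{groots}
The element $g$ has order $q-1$. Every root that is trivial on $g$ belongs to $\{\pm(e_1-e_2),\pm e_4\}$.\footnote{These roots are trivial on $g$ only when $q=8$. For larger $q$, the element $g$ is regular.}
\end{lemma}
\begin{proof}
Up to sign, the values $A+B\theta$ of the long roots on $\mu$ are as follows:
\[
\begin{array}{c|ccccccc}
A+B\theta & 2\pm4\theta & 4\pm5\theta & 4\pm3\theta & 6\pm\theta & 2\pm\theta & 8 & 2\theta\\ \hline
A^2-2B^2 & -28 & -34 & -2 & 34 & 2 & 64 & -8
\end{array}
\]
The value $8$ shows that $g$ has order $q-1$. By (\ref{norm}), a long root can be trivial on $g$ only in the first column, and only when $q=8$. Then $\theta=4$, so $7$ divides $2-4\theta$, the value of $e_1-e_2$, and does not divide $2+4\theta$. For a short root $\beta$ we have $\beta(g)=\beta(\iota g)=(\tau\beta)(g)^{2^m}$, and $\tau e_4=e_1-e_2$.
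\end{proof}

We next describe the actions of $a_0$ and $b_0$ on $\mf{l}$. As a $G_{\Phi_1}$-module, $\mf{l}$ is the sum of $\mf{sl}_3=\mf{h}\oplus\bigoplus_{\alpha\in\Phi_1}kX_\alpha$ and six three-dimensional modules, spanned by the root vectors of the triples
\begin{equation}\label{atriples}
\pm\{e_1+e_2,\,e_1+e_3,\,e_1+e_4\},\quad\pm\{e_1-e_2,\,e_1-e_3,\,e_1-e_4\},\quad\pm\{e_2+e_3,\,e_2+e_4,\,e_3+e_4\}.
\end{equation}
By (\ref{shortaction}), $G_{\Phi_2}$ acts trivially on $\mf{h}$ and on the root vectors of
\[
\Phi_0=\{\pm(e_1+e_3),\ \pm(e_1-e_4),\ \pm(e_3+e_4)\}.
\]
The other long root vectors span six three-dimensional $G_{\Phi_2}$-modules, given by the triples
\begin{equation}\label{btriples}
\pm\{e_3-e_4,\,e_1+e_2,\,e_1-e_2\},\quad\pm\{e_3-e_2,\,e_2+e_3,\,e_1+e_4\},\quad\pm\{e_4-e_2,\,e_2+e_4,\,e_3-e_1\}.
\end{equation}
Each triple in (\ref{btriples}) contains exactly one root of $\Phi_1$.

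A non-trivial three-dimensional representation of $\mr{SL}_3$ is a Frobenius twist of the natural one or of its dual. Since $N$ has no zero entry, we conclude:
\begin{quote}
$(*)$\quad In the basis of root vectors, all nine entries of $a_0-1$ on each triple (\ref{atriples}), and of $b_0-1$ on each triple (\ref{btriples}), are non-zero.
\end{quote}
The root subgroup $1+kN$ contains $a_0$, and its Lie algebra is spanned by $N\in\mf{sl}_3$. By $(*)$, the vector
\[
X=(b_0-1)N
\]
is a linear combination of the eighteen $X_\gamma$ with $\gamma$ long and not in $\Phi_0$, with every coefficient non-zero. In particular Lemma \ref{longshort}(2) applies to $z$.

\begin{lemma}\label{noparabolic}
No proper parabolic subgroup of $G$ contains both $g$ and $z$.
\end{lemma}
\begin{proof}
Let $Q$ be a parabolic subgroup containing both, and let $\mf{q}$ be the image of $\Lie(Q)$ in $\mf{l}$. Let $Z\subset T$ be the two-dimensional subtorus killed by $e_1-e_2$ and $e_4$. By Lemma \ref{groots} it is central in $C_G(g)$, so it lies in every maximal torus containing $g$. Thus $Z\subset Q$. By Lemma \ref{longshort}(2), the Lie algebra $\mf{q}$ contains $X$, and so it contains every $Z$-isotypic component of $X$.

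The restriction of a root $\gamma$ to $Z$ is recorded by the pair $(\gamma_1+\gamma_2,\gamma_3)$. Among the long roots outside $\Phi_0$, each of
\[
\pm(e_1+e_2),\qquad\pm(e_2+e_3),\qquad\pm(e_3-e_4)
\]
is determined by its restriction, so $\mf{q}$ contains these six root vectors. The $Z$-invariant component of $X$ is $cX_{e_1-e_2}+c'X_{e_2-e_1}$, with $cc'\neq0$. Bracketing it with $X_{\pm(e_2+e_3)}$ shows that $\mf{q}$ contains $X_{\pm(e_1+e_3)}$. These eight root vectors generate $\mf{l}$, so $\mf{q}=\mf{l}$. A proper parabolic subgroup omits some long root, and hence $Q=G$.
\end{proof}

\begin{lemma}\label{nofixed}
No non-zero vector of $\mf{l}$ is fixed by both $g$ and $z$.
\end{lemma}
\begin{proof}
By Lemma \ref{groots}, a vector fixed by $g$ has the form $v=h+cX_{e_1-e_2}+c'X_{e_2-e_1}$, with $h\in\mf{h}$. If $z$ fixes $v$, then $a_0b_0v=b_0a_0v$; that is,
\[
(a_0-1)(b_0-1)v=(b_0-1)(a_0-1)v .
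\]
The right side has no component at $e_1+e_3\in\Phi_0$. By $(*)$, the component of $(b_0-1)v$ in the triple $\{e_1+e_2,e_1+e_3,e_1+e_4\}$ is a non-zero constant times $cX_{e_1+e_2}$. By $(*)$ again, the coefficient of $X_{e_1+e_3}$ on the left side is a non-zero constant times $c$. So $c=0$, and in the same way $c'=0$.

The left side now vanishes, so $b_0-1$ kills $(a_0-1)h\in\mf{sl}_3$. The roots of $\Phi_1$ lie in distinct triples (\ref{btriples}), so $(a_0-1)h$ must be a diagonal matrix. Write $h=\mr{diag}(h_1,h_2,h_3)$ and $\kappa=\sum w_jh_j$. The $(i,j)$ entry of $(a_0-1)h=Nh+hN+NhN$ is $w_j(h_i+h_j+\kappa)$. Its vanishing for all $i\neq j$ forces $h_1=h_2=h_3$, and since $h$ has trace zero, $h=0$.
\end{proof}

\begin{prop}\label{generation}
The elements $g$ and $z$ generate $R$.
\end{prop}
\begin{proof}
Suppose that they lie in a maximal subgroup. We go through the cases of Theorem \ref{maximal}. Case (1) is excluded by Lemma \ref{noparabolic}.

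In case (2), suppose first that $D$ has type $B_2B_2$, and take roots with respect to a maximal torus of $D$. Any two long roots of $D$ are equal, opposite or orthogonal. For such a root $\alpha$, the non-zero vector $[X_\alpha,X_{-\alpha}]$ of $\mf{l}$ is therefore fixed by the long root subgroups of $D$. It has weight zero, so it is also fixed by the short root subgroups. Thus $\mf{l}^D\neq0$. The group $N_G(D)/D$ has order $2$, so it fixes a non-zero vector of $\mf{l}^D$. This contradicts Lemma \ref{nofixed}.

Suppose next that $D$ has type $A_2\tilde A_2$. Then $\mf{l}=\mf{sl}_3\oplus W\oplus W'$, where $\mf{sl}_3$ is the Lie algebra of the long root factor, and each of $W$ and $W'$ is a tensor product of non-trivial three-dimensional modules for the two factors. If the involution $z$ lies in $D$, both of its components are transvections, since $\iota$ fixes $z$ and exchanges the factors. A tensor product of two $3\times3$ transvections has four Jordan blocks of size $2$, and $\mf{gl}_3=\mf{sl}_3\oplus k$, so $z-1$ has rank $4+4+4=12$. If $z\notin D$, then $z$ exchanges $W$ and $W'$ and induces an outer involution of $\mf{sl}_3$. On $\mf{gl}_3$ this involution is conjugate, as a linear map, to transposition. So $z-1$ has rank $9+3=12$. Both cases contradict Lemma \ref{longshort}(2).

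For cases (3) and (4), Zsigmondy's theorem gives a prime $p$ modulo which $2$ has order $2m+1$. Then $p>3$, and $p$ divides the order $q-1$ of $g$. It does not divide the order of a group as in (3). In (4), $q_0$ has odd order $r>1$ modulo $p$, so $p$ does not divide
\[
|\Ree(q_0)|=q_0^{12}(q_0^6+1)(q_0^4-1)(q_0^3+1)(q_0-1).
\]

In case (5), $g$ has order $7$. The normalizer of $\langle g\rangle$ in $\mr{PGL}_2(13)$ is dihedral of order $28$, and both conjugacy classes of involutions of $\mr{PGL}_2(13)$ contain an element inverting $g$. So $g$ is a product of two conjugates of $z$. Lemma \ref{longshort}(2) then gives $\dim\mf{l}^g\geq6$, whereas Lemma \ref{groots} gives $\dim\mf{l}^g\leq4$.
\end{proof}

\begin{cor}\label{big}
The group $\Delta=\langle a_0,x_0,\iota a_0,\iota x_0\rangle$ contains $R$.
\end{cor}
\begin{proof}
By (\ref{gP}) and its image under $\iota$, the element $g$ normalizes $\Delta$. Also $1\neq z\in\Delta$. So $\Delta\cap R$ is a non-trivial normal subgroup of the simple group $R=\langle g,z\rangle$.
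\end{proof}

\chapter{The Hurwitz curve}
We now put the basic example into a family. After constructing the Hurwitz curve and its $R$-torsor (\S\ref{setup}), we show that every component has genus zero (\S\ref{braids}) and that the component of the basic example has a $K$-rational point (\S\ref{descent}). Theorem \ref{main} follows, and a variant of the argument (\S\ref{fieldaut}) gives Corollary \ref{autcor}.

\section{Setup}\label{setup}
\begin{defn}
Let $\mc{P}$ be the finite set of pairs $(a,x)\in H\times H$ such that
\[
a\in\mc{A},\qquad x\in\mc{X},\qquad\iota(ax)=(ax)^{-1},\qquad\langle a,x,\iota a,\iota x\rangle\supset R.
\]
\end{defn}
By Lemma \ref{basic}(1) and Corollary \ref{big}, it contains $(a_0,x_0)$. The group $R$ acts on $\mc{P}$ by conjugation, and the action is free by Lemma \ref{irreducible}.

\begin{lemma}\label{conjugacy}
Let $(a,x)$ and $(a',x')$ belong to $\mc{P}$. If $c\in G$ conjugates $(a,x,\iota a,\iota x)$ to $(a',x',\iota a',\iota x')$, then $c\in R$.
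\end{lemma}
\begin{proof}
Since $\iota^2$ is the identity on $H$, the element $\iota(c)$ has the same property. So $c^{-1}\iota(c)$ centralizes $R$, and it is trivial by Lemma \ref{irreducible}.
\end{proof}

Let $B=\PP^1_K-\{0,\pm1,\infty\}$, with coordinate $t$, and let
\[
U=\{(y,t)\in\PP^1\times B:\ y\neq\pm1,\pm t\}.
\]
The family $U\to B$ has the section $y=0$, which is fixed by the involution $\epsilon(y,t)=(-y,t)$. Take $t=i$ as base point, and let $\Pi$ be the geometric fundamental group of the fiber, based at $y=0$. It is topologically generated by loops $\gamma_1,\gamma_2,\gamma_3,\gamma_4$ that run along straight segments to $1,i,-1,-i$ and encircle these points. They satisfy
\[
\gamma_1\gamma_2\gamma_3\gamma_4=1,\qquad\epsilon(\gamma_j)=\gamma_{j+2}\quad(j\in\Z/4).
\]
Sending $\phi$ to $(\phi(\gamma_1),\phi(\gamma_2))$ identifies $\mc{P}$ with a set of continuous homomorphisms $\phi\colon\Pi\to H$ satisfying $\phi\circ\epsilon=\iota\circ\phi$.

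The section gives a decomposition $\pi_1(U)=\Pi\rtimes\pi_1(B)$ of arithmetic fundamental groups. The resulting action of $\pi_1(B)$ on $\Pi$ commutes with $\epsilon$. It sends each $\gamma_j$ to a conjugate of $\gamma_j^n$, for a value $n$ of the cyclotomic character of $\gal{K}$; such an $n$ is odd and congruent to $\pm1$ modulo $q-1$. Hence $\pi_1(B)$ acts on $\mc{P}$, commuting with $R$. Let $Y\to B$ be the corresponding finite \'etale cover, which is defined over $K$. Then
\[
Y\longrightarrow Y/R
\]
is an $R$-torsor. We call $Y/R$ the Hurwitz curve, and write $\overline{Y}$ for the smooth completion of $Y$.

\section{Braid monodromy: the genus}\label{braids}
Let $\delta_1$ be the loop in $B(\mathbb{C})$ that follows the short arc of the unit circle from $i$ toward $1$, encircles $1$, and returns. Let $\delta_0$ and $\delta_\infty$ be the analogous loops along the positive imaginary axis. Along $\delta_1$ the fiber undergoes Dehn twists about two discs, one containing the punctures $1,t$ and the other $-1,-t$. Along $\delta_\infty$ it undergoes a twist about a circle separating $\{0,\pm1\}$ from $\{\pm t\}$, and along $\delta_0$ a twist about a circle separating $\{0,\pm t\}$ from $\{\pm1\}$. With suitable orientations of the three loops, their actions on $\mc{P}$ are therefore
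\begin{equation}\label{braidaction}
\begin{aligned}
\delta_1(a,x)&=\big((ax)\,a\,(ax)^{-1},\ (ax)\,x\,(ax)^{-1}\big),\\
\delta_\infty(a,x)&=\big(a,\ (\iota a\cdot a)\,x\,(\iota a\cdot a)^{-1}\big),\\
\delta_0(a,x)&=\big((x\cdot\iota x)\,a\,(x\cdot\iota x)^{-1},\ x\big).
\end{aligned}
\end{equation}

\begin{lemma}\label{squares}
For $(a,x)\in\mc{P}$, the pair $\delta_\infty^2(a,x)$ is the conjugate of $(a,x)$ by $(a\cdot\iota a)^2\in R$, and $\delta_0^2(a,x)=(a,x)$.
\end{lemma}
\begin{proof}
The element $b=\iota a$ is a short root element. By Lemma \ref{longshort}(1), $(ab)^2=(ba)^2$ is fixed by $\iota$ and commutes with $a$. This gives the first claim. The relation (\ref{tuple}) shows that $x\cdot\iota x=(xbx^{-1})\,a$, which is again a product of a short and a long root element. So its square commutes with $a$, and this gives the second claim.
\end{proof}

\begin{lemma}\label{twist}
The loop $\delta_1$ acts trivially on $\mc{P}/R$.
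\end{lemma}
\begin{proof}
Let $\mc{V}$ be the fiber over $1$ of the multiplication map
\[
\mc{A}\times\mc{X}\times\iota\mc{A}\times\iota\mc{X}\longrightarrow G .
\]
By (\ref{dimensions}), the source is smooth of dimension $104$. We claim that a tuple $(h_1,h_2,h_3,h_4)$ in $\mc{V}$ that generates a subgroup containing $R$ has an open $G$-orbit in $\mc{V}$. The image of the differential at this tuple contains
\[
\sum_{j=1}^4\Ad(h_1\cdots h_{j-1})(1-\Ad h_j)\,\mf{g}.
\]
A linear form vanishing on this subspace is fixed by $h_1$, then by $h_2$, and so on. It is therefore zero, by Lemma \ref{irreducible}. So $\mc{V}$ is smooth of dimension $52$ along the orbit. By the same lemma the orbit has dimension $52$, and the claim follows.

Now let $(a,x)\in\mc{P}$ and $h=ax$, and consider the morphism
\[
f\colon C_G(h)^\circ\longrightarrow\mc{V},\qquad f(c)=(cac^{-1},\ cxc^{-1},\ \iota a,\ \iota x).
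\]
By Lemma \ref{component}, $h^2$ lies in its domain. The tuple attached to $(a,x)$ is $f(1)$. Since $\iota h=h^{-1}$, the tuple attached to $\delta_1(a,x)$ is the conjugate of $f(h^2)$ by $h^{-1}$. Both tuples have open orbits in $\mc{V}$. The preimages of these orbits are non-empty open subsets of the irreducible variety $C_G(h)^\circ$, so they meet. The two orbits are thus equal, and we conclude by Lemma \ref{conjugacy}.
\end{proof}

\begin{prop}\label{genus}
Every geometric component of $\overline{Y}/R$ has genus zero.
\end{prop}
\begin{proof}
Let $C$ be a component, of degree $d$ over the $t$-line. By Lemma \ref{twist} it is unramified over $t=1$. By Lemma \ref{squares} its ramification indices over $0$ and $\infty$ are at most $2$. The only other possible branch point is $t=-1$. The Riemann--Hurwitz formula gives
\[
2\,\mr{genus}(C)-2\leq-2d+\frac d2+\frac d2+(d-1)<0.\qedhere
\]
\end{proof}

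\section{Arithmetic descent: a rational cusp}\label{descent}
The path used to define $\delta_1$ identifies the geometric points of $\overline{Y}$ over $t=1$ with the $\delta_1$-orbits in $\mc{P}$. Let $y_0$ be the point corresponding to $(a_0,x_0)$, and let $c_0$ be its image in $\overline{Y}/R$. We first show that the basic example is determined by its first half.

\begin{lemma}\label{gluing}
If $(a,x)\in\mc{P}$ is $G$-conjugate to $(a_0,x_0)$, then it is $R$-conjugate to $(a_0,x_0)$.
\end{lemma}
\begin{proof}
Let $h\in G$ conjugate $(a_0,x_0)$ to $(a,x)$. Both $h$ and $\iota(h)$ conjugate $P^{-1}=\iota(P)$ to $(ax)^{-1}=\iota(ax)$. So $h^{-1}\iota(h)\in C_G(P)$, and by Lemma \ref{basic}(3) we can write $h^{-1}\iota(h)=c_1c_2$, with $c_1\in C_1$ and $c_2\in\iota(C_1)$. The element $hc_1=\iota(h)c_2^{-1}$ conjugates $(a_0,x_0)$ to $(a,x)$ and $(\iota a_0,\iota x_0)$ to $(\iota a,\iota x)$. It lies in $R$ by Lemma \ref{conjugacy}.
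\end{proof}

\begin{prop}\label{cusp}
The point $c_0$ is $K$-rational.
\end{prop}
\begin{proof}
There is a tautological $H$-torsor $\mc{T}$ on $U\times_BY$, defined over $K$. Namely, if $\phi\in\mc{P}$ has stabilizer $\pi_\phi\subset\pi_1(B)$, then $\phi$ extends to a homomorphism on $\Pi\rtimes\pi_\phi$ that is trivial on the second factor. We examine $\mc{T}$ near the two colliding punctures $1$ and $t$.

In the coordinate $\eta=(y-1)/(t-1)$, the four punctures are
\[
0,\qquad1,\qquad-\frac{2}{t-1},\qquad-\frac{t+1}{t-1}.
\]
So $U$ extends to a smooth family over $B\cup\{1\}$, defined over $K$, whose fiber at $t=1$ is $U_1=\PP^1-\{0,1,\infty\}$. Let $y'\in\overline{Y}(\Qb)$ lie over $t=1$. Choose a finite cover of $\overline{Y}_{\Qb}$ by a smooth curve, with a point over $y'$ whose ramification index is divisible by $|H|$. By Abhyankar's lemma and purity, the pullback of $\mc{T}$ extends uniquely to an \'etale torsor across the fiber at that point. Restricting to this fiber gives an $H$-torsor $\mc{T}_{y'}$ on $U_{1,\Qb}$. Any two choices of cover are dominated by a third, so $\mc{T}_{y'}$ depends only on $y'$, and
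\[
\mc{T}_{\sigma y'}\cong{}^\sigma\mc{T}_{y'}\qquad(\sigma\in\gal{K}).
\]
For $t$ near $1$, the region $\{|\eta|\leq2\}-\{0,1\}$ lies in the fiber of $U$ and does not vary with $t$. Its fundamental group is generated by the transports of $\gamma_1$ and $\gamma_2$. So if $y'$ corresponds to $(a,x)$, then the monodromy of $\mc{T}_{y'}$ around $0$ and $1$ is the pair $(a,x)$, up to conjugation in $H$.

Now let $\sigma\in\gal{K}$, and let $\sigma y_0$ correspond to $(a,x)\in\mc{P}$. Put $\Lambda=\langle a_0,x_0\rangle\subset L$. Apply the branch cycle argument to $\mc{T}_{y_0}$. It shows that $(a,x)$ is $H$-conjugate to a pair $(a',x')$ in $\Lambda$ such that $a'$, $x'$, $a'x'$ are conjugate in $\Lambda$ to $a_0^n$, $x_0^n$, $P^n$, where $n$ is odd and $n\equiv\pm1\pmod{q-1}$. By Lemma \ref{basic}(2), $(a,x)$ is $G$-conjugate to $(a_0,x_0)$. By Lemma \ref{gluing}, it is $R$-conjugate to $(a_0,x_0)$. Thus $\sigma c_0=c_0$.
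\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $C$ be the geometric component of $\overline{Y}/R$ containing $c_0$. By Proposition \ref{cusp} it is defined over $K$ and has a $K$-point. By Proposition \ref{genus}, $C\cong\PP^1_K$. Let $Y_C\subset Y$ be the preimage of $C$. It is an $R$-torsor, defined over $K$, over a dense open subset of $C$, and it remains to show that it is geometrically connected.

Consider the elements $r\in R$ for which the conjugate of $(a_0,x_0)$ by $r$ lies in the orbit of $(a_0,x_0)$ under the geometric fundamental group of $B$. They form a subgroup of $R$, because the two actions commute. This subgroup contains $g$, by (\ref{gP}) and (\ref{braidaction}), and it contains $z$, by Lemma \ref{squares}. By Proposition \ref{generation} it is all of $R$. So an entire fiber of $Y_C\to C$ lies on one geometric component, and $Y_C$ is geometrically connected. Its function field is a regular Galois extension of $K(C)\cong K(w)$ with group $R$.
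\end{proof}

\section{Field automorphisms}\label{fieldaut}
Let $\varphi=\tau^2$ be the Frobenius over $\F_2$. It commutes with $\iota$ and has order $2m+1$ on $H$, and $\Aut(R)=R\rtimes\langle\varphi\rangle$.

\begin{proof}[Proof of Corollary \ref{autcor}]
An element of $\varphi^j\mc{X}$ has eigenvalues $1$ and $s^{\pm2^j}$ on $\mf{s}$. Since $2$ has odd order $2m+1$ modulo $q-1$, the sets $\varphi^j\mc{P}$, for $j\in\Z/(2m+1)$, are disjoint. Their union carries a free action of $\Aut(R)$ and a commuting action of the fundamental group of $\PP^1_{K_0}-\{0,\pm1,\infty\}$. The latter permutes the sets $\varphi^j\mc{P}$ transitively, through $\mr{Gal}(K/K_0)$. We obtain a model of $Y/R$ over $K_0$, with an $\Aut(R)$-torsor on it.

For $\sigma\in\gal{K_0}$, the integer $n$ in the proof of Proposition \ref{cusp} is congruent to $\pm2^j$ modulo $q-1$, for some $j$. After applying $\varphi^{-j}$, that proof shows that $\sigma y_0$ corresponds to an $R$-conjugate of $\varphi^j(a_0,x_0)$. So $c_0$ is $K_0$-rational, and $C$ descends to $\PP^1_{K_0}$. The arithmetic monodromy group of the torsor over $C$ contains $R$ and maps onto $\langle\varphi\rangle$, so it is $\Aut(R)$. Now apply Hilbert's irreducibility theorem. When $q=8$, the classes of $-1$ and $2$ generate $(\Z/7)^\times$, so $K_0=\Q$.
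\end{proof}

\section{Coda}
The proof uses little of the Hurwitz curve. We have not determined the degree of $C$ over the $t$-line, or the full list of branch cycles of $Y_C\to C$. The field $K$ enters through the eigenvalue $s$ of the class $\mc{X}$, so a regular realization over $\Q$ would need different local monodromy.

The extension of $K_0(w)$ in \S\ref{fieldaut} is not regular, since the field automorphisms of $R$ are realized by the constant extension $K/K_0$. For embedding problems one would like them to be geometric:

\begin{question}
Does $\Ree(q)$ have a GAR-realization over $\Qab$, in the sense of \cite[Chapter IV]{malle-matzat}?
\end{question}

\backmatter
\begin{thebibliography}{HJL+26}

\bibitem[Bel80]{belyi} G.~V. Belyi, \emph{On Galois extensions of a maximal cyclotomic field}, Math. USSR Izv. \textbf{14} (1980), 247--256.

\bibitem[BH89]{beukers-heckman} F.~Beukers and G.~Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. \textbf{95} (1989), 325--354.

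\bibitem[Car72]{carter} R.~W. Carter, \emph{Simple groups of Lie type}, Wiley, 1972.

\bibitem[Cra23]{craven} D.~A. Craven, \emph{The maximal subgroups of the exceptional groups $F_4(p^n)$, $E_6(p^n)$ and ${}^2E_6(p^n)$ and related almost simple groups}, Invent. Math. \textbf{234} (2023); updated version, arXiv:2103.04869.

\bibitem[DE06]{debes-emsalem} P.~D\`ebes and M.~Emsalem, \emph{Harbater--Mumford components and towers of moduli spaces}, J. Inst. Math. Jussieu \textbf{5} (2006), 351--371.

\bibitem[FV91]{fried-voelklein} M.~D. Fried and H.~V\"olklein, \emph{The inverse Galois problem and rational points on moduli spaces}, Math. Ann. \textbf{290} (1991), 771--800.

\bibitem[GLY16]{gly} R.~Guralnick, F.~L\"ubeck, and J.~Yu, \emph{Rational rigidity for $F_4(p)$}, Adv. Math. \textbf{302} (2016), 48--58.

\bibitem[GM14]{gm} R.~Guralnick and G.~Malle, \emph{Rational rigidity for $E_8(p)$}, Compos. Math. \textbf{150} (2014), 1679--1702.

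\bibitem[Gol86]{goldman} W.~M. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. \textbf{85} (1986), 263--302.

\bibitem[HJL+26]{m23} X.~Huang, B.~Jackson, K.-H. Lee, B.~Poonen, R.~Pries, and S.~Zhang, \emph{The Mathieu group $M_{23}$ is a Galois group over $\mathbb{Q}$}, arXiv:2608.08538 (2026).

\bibitem[Law95]{lawther} R.~Lawther, \emph{Jordan block sizes of unipotent elements in exceptional algebraic groups}, Comm. Algebra \textbf{23} (1995), 4125--4156.

\bibitem[LS12]{liebeck-seitz} M.~W. Liebeck and G.~M. Seitz, \emph{Unipotent and nilpotent classes in simple algebraic groups and Lie algebras}, Math. Surveys Monogr. \textbf{180}, Amer. Math. Soc., 2012.

\bibitem[LSS92]{lss} M.~W. Liebeck, J.~Saxl, and G.~M. Seitz, \emph{Subgroups of maximal rank in finite exceptional groups of Lie type}, Proc. London Math. Soc. (3) \textbf{65} (1992), 297--325.

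\bibitem[Mal88]{malle:exceptional} G.~Malle, \emph{Exceptional groups of Lie type as Galois groups}, J. Reine Angew. Math. \textbf{392} (1988), 70--109.

\bibitem[Mal91]{malle:maximal} G.~Malle, \emph{The maximal subgroups of ${}^2F_4(q^2)$}, J. Algebra \textbf{139} (1991), 52--69.

\bibitem[MM18]{malle-matzat} G.~Malle and B.~H. Matzat, \emph{Inverse Galois theory}, second ed., Springer, 2018.

\bibitem[MT11]{malle-testerman} G.~Malle and D.~Testerman, \emph{Linear algebraic groups and finite groups of Lie type}, Cambridge Univ. Press, 2011.

\bibitem[SGA1]{sga1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. \textbf{224}, Springer, 1971.

\bibitem[Shi74]{shinoda} K.~Shinoda, \emph{The conjugacy classes of Chevalley groups of type $(F_4)$ over finite fields of characteristic $2$}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{21} (1974), 133--159.

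\bibitem[Ste63]{steinberg} R.~Steinberg, \emph{Representations of algebraic groups}, Nagoya Math. J. \textbf{22} (1963), 33--56.

\bibitem[V\"ol92]{voelklein} H.~V\"olklein, \emph{$\mathrm{GL}_n(q)$ as Galois group over the rationals}, Math. Ann. \textbf{293} (1992), 163--176.

\bibitem[Wei64]{weil} A.~Weil, \emph{Remarks on the cohomology of groups}, Ann. of Math. (2) \textbf{80} (1964), 149--157.

\bibitem[Yun14]{yun} Z.~Yun, \emph{Motives with exceptional Galois groups and the inverse Galois problem}, Invent. Math. \textbf{196} (2014), 267--337.

\end{thebibliography}
\end{document}
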